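\documentclass[11pt]{amsart}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Torus fibrations from holomorphic discs]{Torus fibrations from holomorphic discs on arbitrary Lagrangian tori in rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
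Let $Y$ be a rational symplectic four-manifold with $c_1\cdot\omega>0$, for instance a Looijenga pair with any K\"ahler form. We prove that every Lagrangian torus in $Y$, monotone or not, is a fibre of a Lagrangian torus fibration of an open subset whose base contains a convex polygon cut out in part by Maslov index two discs. The sides given by discs have total affine length at least $c_1\cdot\omega-\epsilon$. This yields a sharp lower bound for the size of toric Weinstein neighbourhoods in terms of the least area of a disc. The main tool is a bend-and-break theorem for symplectic surfaces of any genus in the complement of the torus, which we prove using the Abel--Jacobi map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(Y,D)$ be a Looijenga pair, that is, a rational surface together with an anticanonical cycle. In the SYZ picture \cite{Aur}, one starts from a Lagrangian torus fibration on $Y\setminus D$ and reads the mirror off the holomorphic discs bounded by the fibres. Bardwell-Evans--Cheung--Hong--Lin \cite{BCHL} carried this out for fibres pulled back from a toric model. They showed that the Maslov index zero discs reproduce the scattering diagram of Gross--Hacking--Keel \cite{GHK}. Under a semi-Fano hypothesis, they also showed that the Maslov index two discs are counted by broken lines. In such computations the torus is known in advance to be a fibre.

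We study the converse problem: given nothing but a Lagrangian torus $L\subset Y$, recover a fibration from its discs. The toric case shows what to expect. There the base is a polygon, each side is the locus where the area of a Maslov index two disc becomes zero, and the affine perimeter is the area $c_1\cdot\omega$ of the anticanonical divisor.

For a general torus, Weinstein's theorem gives a fibration over a base of uncontrolled size. Holomorphic discs bound this size from \emph{above}; see Cieliebak--Mohnke \cite{CM} and Shelukhin--Tonkonog--Vianna \cite{STV}. Dimitroglou Rizell--Goodman--Ivrii \cite{DGI} showed that every torus in $\PP^2$ or $\PP^1\times\PP^1$ is Lagrangian isotopic to a toric fibre, but their isotopy does not preserve areas. Kaveh \cite{Kav} constructed large fibrations from Newton--Okounkov bodies, but there the tori are produced by the construction and cannot be prescribed.

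The closest earlier work is the recent preprint of Adaloglou--Hauber \cite{AH}, which classifies the \emph{monotone} tori in $\PP^2$. They find three disjoint families of Maslov index two discs by analysing the periods of the disc potential, and then apply inflation. That analysis needs the potential to be an invariant Laurent polynomial. For a non-monotone torus it changes across walls, and the walls can be dense, as in the scattering diagrams of \cite{BCHL}.

Our main theorem needs no hypothesis on the torus. Write $T=\R^2/\Z^2$ and $T^*T=T\times\R^2$. We call a surface with boundary on $L$ \emph{radial} if near $L$ it consists of straight half-cylinders over closed geodesics (see Notation below).

\begin{theorem}[see Section \ref{sec:fibration}]\label{thm:main}
Let $(Y,\omega)$ be a rational symplectic four-manifold with $c_1\cdot\omega>0$, let $L\subset Y$ be a Lagrangian torus, and let $\epsilon>0$. There are a compact convex polygon $\Delta\subset\R^2$ containing $0$, an open set $U\supset\Delta$, and a symplectic embedding
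\[
T\times U\hookrightarrow Y\qquad\text{taking }T\times\{0\}\text{ to }L,
\]
with the following property. There are sides $e_1,\dots,e_m$ of $\Delta$ and radial discs $\beta_1,\dots,\beta_m$ of Maslov index two, pairwise disjoint away from $L$, such that
\begin{enumerate}
\item $e_i$ lies on the line $\{x: a_i+\langle x,\partial\beta_i\rangle=0\}$, where $(1-\epsilon)\omega(\beta_i)\le a_i\le\omega(\beta_i)$;
\item the affine lengths of $e_1,\dots,e_m$ add up to at least $c_1\cdot\omega-\epsilon$.
\end{enumerate}
\end{theorem}

The class $\beta_i$ has area $\omega(\beta_i)+\langle x,\partial\beta_i\rangle$ on the fibre over $x$. Thus the fibration extends almost until these discs collapse, and it does so along a boundary as long as an entire anticanonical divisor. The hypothesis $c_1\cdot\omega>0$ holds for every Looijenga pair and every K\"ahler form.

Let $\Psi(L)$ be the infimum of the areas of radial Maslov index two discs. It is a geometric counterpart of the invariant of \cite{STV}, and it is positive by Lemma \ref{lem:positive}.

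\begin{corollary}[see Section \ref{sec:app}]\label{cor:main}
Let $Y$ and $L$ be as in Theorem \ref{thm:main}, and let $\epsilon>0$.
\begin{enumerate}
\item $L$ is a fibre of an embedded $T\times U$, with $U$ convex and open, of volume at least $\frac12\Psi(L)\,c_1\cdot\omega-\epsilon$. If $L$ is monotone, this is at least $\mathrm{vol}(Y)-\epsilon$.
\item $L$ can be moved through pairwise disjoint Lagrangian tori to one that bounds an embedded symplectic Maslov index two disc of area less than $\epsilon$.
\end{enumerate}
\end{corollary}

The monotone case shows that the constants in Theorem \ref{thm:main}(2) and Corollary \ref{cor:main}(1) cannot be improved. For monotone tori in $\PP^2$, the corollary also follows from \cite{AH}.

The discs come from a bend-and-break theorem, Theorem \ref{thm:break}. Its numerical consequence is an analogue for Lagrangian tori of Mori's theorem that $K$-negative extremal rays are spanned by rational curves \cite{Mori}.

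\begin{theorem}[see Section \ref{subsec:count}]\label{thm:cone}
Let $L$ be a Lagrangian torus in a rational symplectic four-manifold. Let $\Sigma$ be a connected radial surface, of any genus and with any number of boundary components, that is not an exceptional sphere. Then
\[
\omega(\Sigma)\ \ge\ \tfrac12\,\mu(\Sigma)\,\Psi(L).
\]
\end{theorem}

To enlarge a neighbourhood of $L$ by inflation, one needs a punctured holomorphic curve in $Y\setminus L$ with a large Newton polygon in the sense of Hutchings--Sullivan \cite{HS}. The main obstacle is the \emph{position} of this polygon. Enumerative existence theorems do not control it, and if the polygon misses the origin, inflation replaces $L$ by a torus with different areas. We therefore start from a Donaldson surface, whose polygon is the origin itself, and show that the polygon can be made to grow. Suppose a component of positive Maslov index moves in a family that never breaks towards $L$. Intersecting the members of the family with a fixed member maps the family to a symmetric product, and the Abel--Jacobi map then yields contradictory values for a degree. The use of symmetric products is inspired by Donaldson--Smith \cite{DS}, who apply them to the fibres of a Lefschetz pencil. When the growth stops, the Hodge index theorem shows that almost all of the positive Maslov index is carried by discs.

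We do not obtain a Hamiltonian classification of non-monotone tori. Nor do we show that the fibration can fill almost all the volume when $L$ is not monotone. Remark \ref{rmk:limits} identifies the missing volume.

Section \ref{sec:prelim} collects the facts we need about curves in $Y\setminus L$. Section \ref{sec:break} contains the bend-and-break theorem and the proof of Theorem \ref{thm:cone}. The fibration is constructed in Section \ref{sec:fibration}, and Section \ref{sec:app} gives the applications.

\subsection*{Notation}
\begin{itemize}
\item $(Y,\omega)$ is a closed symplectic manifold diffeomorphic to a rational surface, and $L\subset Y$ is a Lagrangian torus. We write $c_1\cdot\omega$ and $\omega\cdot\omega=2\,\mathrm{vol}(Y)$ for the cup products.
\item We fix a Weinstein chart around $L$, with coordinates $(\theta,x)\in T\times\R^2$ and $\omega=d(x\cdot d\theta)$. We put $x=r\,e(\varphi)$, where $e(\varphi)=(\cos\varphi,\sin\varphi)$.
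\item For primitive $v\in\Z^2=H_1(L)$, the angle $\varphi_v$ is defined by $e(\varphi_v)=v/|v|$, and $v^\perp$ is the rotation of $v$ by $\pi/2$. A segment parallel to $v^\perp$ has affine length equal to its length divided by $|v|$.
\item A \emph{radial surface} is a compact symplectic surface that is embedded away from $L$ and meets $L$ only in its boundary, which may be empty. Near $L$ it is required to be a union of distinct half-cylinders $\{\theta\in\gamma,\ x\in\R_{\ge0}v\}$, where $\gamma$ is a closed geodesic of primitive class $v$. The corresponding boundary component has class $-v$.
\item $\mu$ is the Maslov index and $c=\mu/2$. An \emph{exceptional sphere} is an embedded symplectic sphere of square $-1$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The complement of the torus}
Since $b^+(Y)=1$ and $[L]\cdot[L]=\omega([L])=0$, the torus is null-homologous. Hence $H_1(Y\setminus L;\Z)\cong\Z$, generated by a circle on which $\theta$ and $r$ are constant.

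\begin{lemma}\label{lem:framing}
For small $x\neq0$, every loop in $T\times\{x\}$ is null-homologous in $Y\setminus L$.
\end{lemma}

\begin{proof}
Suppose that a primitive loop has class $l\in\Z$. Luttinger surgery along it with coefficient $j$ gives a symplectic manifold with first homology $\Z/(1+jl)$. Luttinger surgery preserves the symplectic Kodaira dimension \cite{HL}. So this manifold is rational or ruled \cite{Liu}, and its first homology has no torsion. As $j$ is arbitrary, $l=0$.
\end{proof}

For small $r_0>0$, put $N=\{r\le r_0\}$ and $W=Y\setminus\mathrm{Int}\,N$. The contact form $\alpha=e(\varphi)\cdot d\theta$ on $\partial W=T^3$ is Morse--Bott. For each primitive $v$ there is a circle of simple Reeb orbits of class $v$ and action $|v|$, filling the torus $\{\varphi=\varphi_v\}$. By Lemma \ref{lem:framing}, we can choose a relative $2$-cycle $B_v$ in $W$ that agrees near $\partial W$ with the radial cylinder over one of these orbits.

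\subsection{Holomorphic curves}\label{subsec:curves}
On a collar of $\partial W$, choose a coordinate $s$ with $r=r(s)\searrow r_0$ as $s\to-\infty$ and with $r'(s)=s^{-2}$ for $s\ll0$. The \emph{standard} almost complex structure there is
\[
J\partial_s=e(\varphi)\cdot\partial_\theta,\qquad J\partial_\varphi=e'(\varphi)\cdot\partial_\theta .
\]
It is compatible with $\omega$ and gives $\mathrm{Int}\,W$ a negative cylindrical end.

Fix a closed $2$-form $\sigma$ vanishing near $N$. It will serve only to handle irrational periods, and $\sigma=0$ is allowed. Let $\cJ$ be the set of almost complex structures on $\mathrm{Int}\,W$ that are standard for $s\ll0$ and tamed by both $\omega+\sigma$ and $\omega-\sigma$.

A \emph{curve} is a finite energy $J$-holomorphic curve with $J\in\cJ$. Let $A(C)$ be the total action of the ends of a curve $C$. Closing $C$ up by radial cylinders in $N$ gives a class in $H_2(Y,L)\cong H_2(W,\partial W)$. We write $\omega(C)$ and $2c(C)$ for the area and Maslov index of this class. Then
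\begin{equation}\label{eq:action}
\omega(C)=\int_C\omega+r_0A(C)>r_0A(C),\qquad |\sigma(C)|\le\omega(C).
\end{equation}
We use the following standard facts; see also \cite{DGI}, where the same cylindrical end is used.

\smallskip\noindent
(a) \emph{Asymptotics} \cite{Sie}. Near an orbit of class $v$, let $t$ be the coordinate along the orbit. Let $w=(\varphi-\varphi_v)+i\psi$ be the normal coordinate, where $\psi=e'(\varphi_v)\cdot\theta+\mathrm{const}$. An end of a curve, and the difference of two ends, is either zero or asymptotic to a solution of
\[
\partial_s\varphi=\partial_t\psi-(\varphi-\varphi_v),\qquad \partial_s\psi=-\partial_t\varphi
\]
that decays exponentially as $s\to-\infty$. The decaying modes have positive winding number. There is a two-dimensional space of them for each positive winding number, and the rate of decay increases strictly with the winding number. So they are ordered exactly as the monomials in $z=e^{s+it}$ are.

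\smallskip\noindent
(b) \emph{Intersections.} For surfaces with ends on simple orbits, the intersection number is defined after translating the ends apart by elements of $T$. It does not depend on the translations. Let $C$ be a simple curve of genus $g$ whose $b$ ends lie on distinct simple orbits. Then
\begin{equation}\label{eq:adj}
C\cdot C=c(C)+2g-2+b+2\delta(C),
\end{equation}
where $\delta(C)\ge0$ vanishes exactly when $C$ is embedded.

\smallskip\noindent
(c) \emph{Transversality} \cite{Wen}. The index of a curve is $2c-\chi$ if its asymptotic orbits may move, and $2(c+g-1)$ if they are fixed. Simple curves are regular for generic $J$. With fixed orbits, an immersed curve with $c\ge1$ is regular for every $J$. It remains regular when up to $c-1$ point constraints are imposed.

\smallskip\noindent
(d) \emph{Compactness} \cite{BEHWZ}. A sequence of curves of bounded genus and area has a subsequence converging to a building. The top level, regarded as a sum of simple curves with multiplicities, has the same class in $H_2(W,\partial W)$ as the curves far along the subsequence. Its action is at least theirs, with equality only if all lower levels cover trivial cylinders.

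\subsection{Admissible surfaces}
\begin{defn}
An \emph{admissible surface} is an embedded, possibly disconnected curve for some $J\in\cJ$, such that its ends coincide with trivial cylinders over distinct simple orbits, and each of its components has non-negative square.
\end{defn}

Each component of an admissible surface closes up to a radial surface.

\begin{lemma}\label{lem:smooth}
Let $C=\sum m_iC_i$, where the $C_i$ are distinct simple curves for one $J\in\cJ$. Assume that each $C_i$ satisfies $2c\ge\chi$ or is a component of an admissible surface. Assume also that $C\cdot C_i\ge0$ whenever $C_i$ is an exceptional sphere. Then there is an admissible surface with the same class in $H_2(W,\partial W)$, the same action, and the same intersection number with every $B_v$.
\end{lemma}

\begin{proof}
We modify the curves in three steps. On the collar only the $\omega$-symplectic condition has to be kept. Elsewhere each modification is built from $C^1$-small perturbations and holomorphic models in small charts. Tangent planes therefore stay as close as we like to complex lines, and each new configuration is holomorphic for some element of $\cJ$.

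First consider all the ends converging to covers of one simple orbit. By (a), the braid that they cut out on $\{s=s_0\}$, for $s_0\ll0$, is isotopic to the braid of a union of germs $\zeta\mapsto(z,w)=(\zeta^m,p(\zeta))$ with $p$ a polynomial. Perturb these germs so that they are immersed, have only nodes, and cross $\{z=0\}$ transversely at distinct points. Near $z=0$ they are then graphs, which we deform to distinct constant graphs with $\varphi=\varphi_v$.

Below $s_0$, shrink the $w$-coordinate of the original ends. Then insert the braid isotopy and this model, with $w$ scaled by a very small constant. The result is symplectic. Indeed, $\omega=r'(s)\,ds\wedge dt+r\,d\varphi\wedge d\psi$ up to mixed terms of order $|w|$, and the ends decay exponentially while $r'(s)=s^{-2}$. Moreover, the inserted piece is an orientation-preserving branched cover of the cylinder, holomorphic near its branch points.

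Second, perturb the interior singularities to positive transverse double points \cite[Appendix E]{MS}, and smooth the self-intersections of each $C_i$. Neither step increases $\chi(C_i)$. Each $C_i$ is now embedded, with square $c-\chi$. If $2c\ge\chi$, this square is negative only when $\chi=2$ and $c=1$, that is, for an exceptional sphere.

Third, replace each non-exceptional $m_iC_i$ by $m_i$ push-offs meeting positively. Let $E$ be an exceptional sphere in the sum. Since $C\cdot E\ge0$, it meets another surface $C'$ of the configuration. Replace one copy of $C'$ and one copy of $E$ by a smoothing of $C'\cup E$, which has non-negative square. Near $E$, this smoothing can be taken to be the graph of a normal section with $C'\cdot E$ simple poles and $C'\cdot E-1$ positive zeros. So it meets the remaining copies of $E$ positively. The same applies to $C'$ if it is exceptional too. Repeating this removes all exceptional spheres. Finally, smooth all remaining double points.

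The ends were altered only inside thin neighbourhoods of their orbits, and they return to the same tori $\{\varphi=\varphi_v\}$. So the action and the intersection numbers with the $B_v$ are unchanged.
\end{proof}

\section{Bend-and-break in the complement of a Lagrangian torus}\label{sec:break}

\subsection{Breaking a moving curve}

\begin{theorem}\label{thm:break}
Let $Z$ be an admissible surface, and let $\Sigma$ be a component of genus $g$ with $c=c(\Sigma)\ge1$ and $n:=c+g-1\ge1$. There is a $J\in\cJ$ with the following properties.
\begin{enumerate}
\item $Z$ is holomorphic, and every simple curve other than the components of $Z$ is regular.
\item Some sequence of curves with the same ends and class as $\Sigma$ converges to a building whose top level has action greater than $A(\Sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose distinct points $p_1,\dots,p_n\in\Sigma$ and a $J\in\cJ$ that makes $Z$ holomorphic. Let $\mathbf D$ be the normal Cauchy--Riemann operator of $\Sigma$, acting on sections that decay at the ends. By (c) it is surjective, and its kernel has real dimension $2n$. Changing the normal derivative of $J$ along a compact piece of $\Sigma$ adds to $\mathbf D$ an arbitrary antilinear term of order zero supported there. By the usual transversality argument we may therefore assume that
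\begin{equation}\label{eq:points}
\text{no non-zero element of $\ker\mathbf D$ vanishes at all of $p_1,\dots,p_n$.}
\end{equation}
No curve is contained in the collar. So a generic perturbation of $J$ away from $Z$ and the collar achieves (1), both for moving orbits and for orbits fixed among those of $\Sigma$.

Suppose that (2) fails. We use \v Cech cohomology throughout.

\smallskip\noindent
\emph{Step 1. A compact space of curves with a fundamental class.}
Let $b$ be the number of ends of $\Sigma$. Let $\cM$ be the space of connected embedded curves with the same asymptotic orbits and class as $\Sigma$. By (c) it is a manifold of dimension $2n$. Let $K$ be its closure in the space of currents.

By our assumption and (d), the lower levels of every limit building cover trivial cylinders. Since the orbits are simple and distinct, these covers have degree one. Hence $K$ is compact and metrizable, and each $C\in K$ has connected support and the same ends as $\Sigma$. Moreover, the convergence at the ends is uniform. That is, for $s\ll0$ all $C\in K$ consist of $b$ uniformly small graphs over the ends of $\Sigma$.

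We claim that $K\setminus\cM$ has covering dimension at most $2n-2$. The count follows Taubes; see \cite{McD}. Write $b(C)$ for the number of ends and put
\[
I(C)=C\cdot C+c(C)-b(C).
\]
This is an even integer, equal to $2n$ on $K$. By \eqref{eq:adj} and (c), a regular simple curve $C_i$ moves, with its orbits fixed, in a manifold of dimension $I(C_i)-2\delta(C_i)\ge0$. Combining this inequality with \eqref{eq:adj} shows that $C_i\cdot C_i\ge0$ unless $C_i$ is an exceptional sphere.

Let $C\in K\setminus\cM$. The surface $\Sigma$ is not a component of $C$, by area. Any other component of $Z$ has zero intersection with $C$ and non-negative square. So it can occur in $C$ only if $C$ is a multiple of it, and this accounts for finitely many points of $K$. In all other cases write $C=C'+E$, where $E$ collects the exceptional spheres, which are rigid, and $C'=\sum m_iC_i$. Then
\[
I(C')=\sum_i m_iI(C_i)+\sum_i(m_i^2-m_i)\,C_i\cdot C_i+2\sum_{i<j}m_im_j\,C_i\cdot C_j\ \ge\ \sum_i I(C_i).
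\]
There are four possibilities.
\begin{itemize}
\item If $E\ne0$, then $I(C)-I(C')=\Sigma\cdot E+C'\cdot E+c(E)>0$.
\item If $E=0$ and there are several $C_i$, two of them meet, so the displayed inequality is strict.
\item If $C=m_1C_1$ with $m_1\ge2$, then $C_1$ is closed and $c(C_1)>0$. Hence $I(C_1)>0$, and the inequality is again strict.
\item If $C=C_1$, then $\delta(C_1)>0$.
\end{itemize}
By parity, in each case $C$ belongs to a family of dimension at most $2n-2$. Thus $K\setminus\cM$ is a countable union of compact sets of dimension at most $2n-2$, which proves the claim.

It follows that $H^{2n}_c(\cM;\Z/2)\to H^{2n}(K;\Z/2)$ is an isomorphism. Evaluation on the fundamental class of $\cM$ then defines
\[
\deg:H^{2n}(K;\Z/2)\to\Z/2 .
\]

\smallskip\noindent
\emph{Step 2. Defining sections.}
Choose $\theta_0\in T$ off the $b$ geodesics underlying the ends of $\Sigma$. For $s_1\ll0$, the circle $\ell=\{\theta=\theta_0,\ s=s_1\}$ is disjoint from every $C\in K$. Let $W_0\subset\mathrm{Int}\,W$ be the compact manifold obtained by removing $\{s<s_1-1\}$. We may assume that it contains the $p_j$ in its interior. The circle $\ell$ generates $H_1(W_0;\Z)$.

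Let $\cL\to W_0$ be a Hermitian line bundle whose Chern class is dual to $\Sigma$. We construct sections $\tau_C$ of $\cL$, for $C\in K$, with the following properties: $\tau_C(y)$ is jointly continuous in $(C,y)$, and $\tau_C$ vanishes exactly on $C$, winding around each component according to its multiplicity.

Fix a unitary connection $\nabla$ with Chern form $\varpi$. Green's operator gives $1$-currents $\xi_C$ with $d\xi_C=C-\varpi$. Away from $C$ they are smooth and depend continuously on $C$. Add to $\xi_C$ a multiple of a fixed closed $1$-form so that $\int_\ell\xi_C$ equals a fixed constant. Choose this constant so that $\nabla-2\pi i\,\xi_C$ has trivial holonomy along $\ell$. This connection is flat off $C$. Its holonomy is trivial, because $H_1(W_0\setminus C)$ is generated by $\ell$ and the meridians of $C$. Take its unit parallel section with a fixed value at a point of $\ell$, and multiply by the distance to $C$. This is $\tau_C$.

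\smallskip\noindent
\emph{Step 3. Divisors on $\Sigma$.}
Let $\bar\Sigma$ be the closed Riemann surface obtained by filling in the punctures, and put
\[
d=\Sigma\cdot\Sigma-b=2g-2+c\ \ge 0 .
\]
Each $C\in K':=K\setminus\{\Sigma\}$ defines an effective divisor $f(C)$ on $\bar\Sigma$ as follows. At a point of $\Sigma$ we take the local intersection number with $C$. At a puncture we take $w_j-1$, where $w_j\ge1$ is the asymptotic winding number of the corresponding end of $C$ around $\Sigma$, given by (a). Translating that end creates $w_j$ intersection points, so $f(C)$ has degree $d$.

The degree of $f(C)$ in a small disc of $\bar\Sigma$ is determined by a winding number along the boundary circle. Near the punctures this uses the uniformity in Step 1. Hence
\[
f:K'\to\Sym^d\bar\Sigma
\]
is continuous. Let $\widehat K$ be the real blow-up of $K$ at the manifold point $\Sigma$, with exceptional locus $\PP(\ker\mathbf D)\cong\R\PP^{2n-1}$. A non-zero element of $\ker\mathbf D$ has a divisor defined by the same rule. This extends $f$ continuously to $\widehat K$.

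Put $\Sigma_0=\Sigma\cap\mathrm{Int}\,W_0$. On $K'\times\Sigma_0$ there are two classes in $H^2$ with support in $\{(C,y):y\in C\}$. One is the Euler class of $(\cL,\tau)$, and the other is the pull-back under $f$ of the class of the universal divisor. They are equal. Indeed, in local trivializations the quotient of the two defining sections has no winding on any slice $\{C\}\times\Sigma_0$. So it has, locally, a continuous logarithm off the support, and a partition of unity turns these logarithms into a homotopy of the two sections. We draw two conclusions.
\begin{enumerate}
\item[(i)] For $p\in\Sigma_0$, the function $C\mapsto\tau_C(p)$ on $K'$ has Euler class $f^*\eta_p$, as a class with supports. Here $\eta_p$ is the class of the hypersurface of divisors containing $p$.
\item[(ii)] The map $f^*$ vanishes on $H^1(\Sym^d\bar\Sigma;\Z)$. This group is generated by the slant products of the universal divisor class with loops in $\Sigma_0$ \cite{Mac}, whereas $c_1(\cL)$ is pulled back from $\Sigma_0$.
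\end{enumerate}
Statement (ii) holds on $\widehat K$ as well. The reason is that a punctured neighbourhood of the exceptional locus is, up to homotopy, a connected double cover of that locus, and $H^1$ has no torsion.

Since $d>2g-2$, the Abel--Jacobi map makes $\Sym^d\bar\Sigma$ a $\C\PP^{n-1}$-bundle over the Jacobian. By (ii), $f$ lifts on $\widehat K$ to the pull-back of this bundle to the universal cover $\C^g$. That space has the homotopy type of $\C\PP^{n-1}$. Therefore
\begin{equation}\label{eq:vanish}
f^*(\eta_{p_1}\cdots\eta_{p_n})=0\quad\text{in }H^{2n}(\widehat K;\Z/2).
\end{equation}

\smallskip\noindent
\emph{Step 4. The degree.}
Consider the continuous map
\[
F:K\to\cL_{p_1}\oplus\dots\oplus\cL_{p_n}\cong\C^n,\qquad F(C)=(\tau_C(p_1),\dots,\tau_C(p_n)).
\]
By \eqref{eq:points}, $\Sigma$ is an isolated zero. So $F^{-1}(0)=\{\Sigma\}\sqcup S$ with $S$ compact. The generator of $H^{2n}(\C^n,\C^n\setminus0;\Z/2)$ pulls back to a sum $u_\Sigma+u_S$ of classes supported on these two sets. It vanishes in $H^{2n}(\C^n)$, so
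\[
\deg u_\Sigma+\deg u_S=0 .
\]

A curve $C$ near $\Sigma$ is the graph of a normal section $\nu_C$. Apply the uniqueness argument of Step 3 on a normal disc through $p_j$. It shows that $\tau_C(p_j)$ and $\nu_C(p_j)$ have the same Euler class near $\Sigma$. By \eqref{eq:points}, the map $C\mapsto(\nu_C(p_j))_j$ is a local diffeomorphism. Thus $\deg u_\Sigma=1$.

On the other hand, (i) gives $u_S=f^*(\eta_{p_1}\cdots\eta_{p_n})$ on $K'$. By \eqref{eq:points}, the support of this product in $\widehat K$ misses the exceptional locus, so it is still contained in $S$. The degree of a class with compact support in $K'$ is the same whether it is computed in $K$ or in $\widehat K$. So \eqref{eq:vanish} gives $\deg u_S=0$, a contradiction.
\end{proof}

\subsection{Counting the discs}\label{subsec:count}

\begin{prop}\label{prop:max}
For every admissible surface $Z_0$ there is an admissible surface $Z$, with the same class in $H_2(W,\partial W)$, such that
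\begin{enumerate}
\item every component of $Z$ has either $c\le0$, or $c=1$ and genus zero;
\item $Z\cdot B_v\le Z_0\cdot B_v$ for every primitive $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $Z=Z_0$. If a component $\Sigma$ violates (1), apply Theorem \ref{thm:break}, and replace $\Sigma$ by the top level of the resulting building. The new sum $C$ has the same class and larger action.

The lower levels meet a generic trivial cylinder non-negatively, so $C\cdot B_v\le Z\cdot B_v$. The simple components of $C$ are regular or are components of $Z$. If $E$ is an exceptional sphere among them, then $C\cdot E=Z\cdot E\ge0$, because $Z$ and $E$ are holomorphic for the same $J$. So Lemma \ref{lem:smooth} turns $C$ into an admissible surface.

By \eqref{eq:action} the action stays below $\omega(Z_0)/r_0$. Only finitely many sums of lengths of lattice vectors lie below this bound, so the process stops.
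\end{proof}

A component with $c=1$, genus zero and one end will be called a \emph{plane}. It has square zero and closes up to a radial disc of Maslov index two.

\begin{lemma}\label{lem:count}
For each $R>0$ there is a constant $M$, depending only on $R$, $r_0$ and $\omega\cdot\omega$, with the following property. Any $Z$ as in Proposition \ref{prop:max} has at least
\[
c(Z)-\omega(Z)/R-M
\]
components that are planes of area at most $R$.
\end{lemma}

\begin{proof}
At least $c(Z)$ components have $c=1$, and at most $\omega(Z)/R$ components have area greater than $R$. A component with $c=1$ and $b$ ends has square $b-1\ge0$. It remains to bound the number of those with $b\ge2$ and area at most $R$.

By \eqref{eq:action}, there are finitely many possibilities for the list of classes of their ends. Let $C_1$ and $C_2$ be two such components with the same list. Their difference closes up, along the tori $\{\varphi=\varphi_v\}$, to a class $\kappa\in H_2(Y)$. Since $C_1$ and $C_2$ are disjoint,
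\[
\kappa\cdot\kappa=2(b-1)\ge2,\qquad \omega(\kappa)=\omega(C_1)-\omega(C_2).
\]
As $b^+(Y)=1$, we have $\omega(\kappa)^2\ge(\omega\cdot\omega)(\kappa\cdot\kappa)\ge2\,\omega\cdot\omega$. So the areas of components with the same list are separated by at least $\sqrt{2\,\omega\cdot\omega}$, and their number is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We may assume that $c(\Sigma)\ge1$. Take $\sigma=0$, and take $r_0$ so small that $\Sigma$ is a union of radial cylinders near $N$. By \eqref{eq:adj}, $\Sigma\cap W$ has non-negative square, so it is admissible. Apply Lemma \ref{lem:smooth} to $k\Sigma$, and then Proposition \ref{prop:max} and Lemma \ref{lem:count}. Every component has positive area, and every plane has area at least $\Psi(L)$. Hence, for large $R$ and $k$,
\[
k\,\omega(\Sigma)\ \ge\ \Psi(L)\big(k\,c(\Sigma)-k\,\omega(\Sigma)/R-M\big).
\]
Divide by $k$, let $k\to\infty$, and then let $R\to\infty$.
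\end{proof}

\section{Construction of the fibration}\label{sec:fibration}

In this section we prove Theorem \ref{thm:main}.

\subsection{The initial surface}
We use the following form of Donaldson's theorem, due to Auroux--Gayet--Mohsen \cite{AGM}; see \cite{CW} for the relative class. Suppose that $L$ is Lagrangian for $\omega_1$, that $[\omega_1]\in H^2(Y,L;\Q)$, and that $J_1$ is compatible with $\omega_1$. Then for large and sufficiently divisible $k_0$ there is a closed embedded surface in $Y\setminus L$ that is Poincar\'e dual to $k_0[\omega_1]\in H^2(Y,L)$. Its tangent planes are arbitrarily close to $J_1$-complex lines.

We make our choices in the following order.
\begin{enumerate}
\item Take $R$ large, and then $\delta>0$ small.
\item Take a small closed form $\sigma$, compactly supported in $Y\setminus L$, such that
\[
\omega_1=\omega+\delta\sigma
\]
has rational class in $H^2(Y,L)$, and such that $\omega\pm\sigma$ tame some $J_1$ compatible with $\omega_1$. Put $\omega_2=\omega-(1-\delta)\sigma$, so that
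\[
\omega=(1-\delta)\omega_1+\delta\omega_2 .
\]
\item Take a surface as above. Then take $r_0$ so small that this surface and the support of $\sigma$ are disjoint from $N$. The surface is admissible, since each component $C$ has square $k_0\omega_1(C)>0$.
\item Apply Lemma \ref{lem:smooth} to a large multiple of this surface. This gives a closed admissible surface $Z_0$ dual to $k[\omega_1]$. The degree $k$ can be made as large as we like while $r_0$ stays fixed.
\end{enumerate}

Let $Z$ be obtained from $Z_0$ by Proposition \ref{prop:max}. By Lemma \ref{lem:count}, it has at least
\begin{equation}\label{eq:planes}
k\,c_1\cdot\omega_1-k\,(\omega\cdot\omega_1)/R-M\ \ge\ k\,(c_1\cdot\omega-\epsilon/2)
\end{equation}
planes of area at most $R$. The inequality holds for suitable $R$, $\delta$, $\sigma$ and $k$, because $M$ does not depend on $k$. We may assume that the right-hand side is positive.

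Let $v_1,\dots,v_b$ be the classes of the ends of $Z$. They add up to zero, since $Z$ is homologous to the closed surface $Z_0$. Put
\[
h(v)=Z_0\cdot B_v-Z\cdot B_v\ \ge\ 0 .
\]
This does not depend on the choice of $B_v$, as $Z$ and $Z_0$ have the same relative class. If $\beta$ is a plane in $Z$ with end of class $v$, we may take $B_v=\beta$. Since $Z\cdot\beta=\beta\cdot\beta=0$, we get
\begin{equation}\label{eq:height}
h(v)=k\,\omega_1(\beta)>0 .
\end{equation}

\subsection{The Thom form and its polygon}
We now prepare to inflate along $Z$, adapting the method of Lalonde--McDuff \cite{LM}. Let $J\in\cJ$ make $Z$ holomorphic, and choose a thin tubular neighbourhood whose fibres are complex along $Z$. The normal bundle has a connection with non-negative curvature that is trivial near $\partial W$. We take it flat over the planes.

The associated Thom form $\eta$ is a non-negative combination of two decomposable forms. Their kernels are the horizontal planes and the fibres, and $\omega_1$ and $\omega_2$ are positive on both. Hence
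\begin{equation}\label{eq:semipos}
\omega_1\wedge\eta\ge0,\qquad\omega_2\wedge\eta\ge0,\qquad\eta\wedge\eta\ge0\qquad\text{on }W.
\end{equation}

Near $\partial W$, the $j$-th end contributes $f_j(\varphi,\psi_j)\,d\varphi\wedge d\psi_j$ to $\eta$. Here $\psi_j=v_j^\perp\cdot\theta\in\R/\Z$, and $f_j\ge0$ has integral one and is supported near $\varphi=\varphi_{v_j}$. Let $\rho_j(\varphi)$ be the average of $f_j$ over $\psi_j$, and choose $G_j$ with $\partial_{\psi_j}G_j=\rho_j-f_j$. Add $-d(\chi_0(r)G_j\,d\varphi)$ to $\eta$, where the cut-off $\chi_0$ equals $1$ near $\partial W$ and is supported in the collar.

This keeps \eqref{eq:semipos}. Indeed, on the collar every term of $\eta$ contains $d\varphi$, and $\omega\wedge dr\wedge d\varphi=0$. The new coefficient of $d\varphi\wedge d\psi_j$ is a convex combination of $f_j$ and $\rho_j$. Near $\partial W$ we now have
\[
\eta=d\big(y(\varphi)\cdot d\theta\big),\qquad y'(\varphi)=\sum_j\rho_j(\varphi)\,v_j^\perp .
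\]
Thus $y$ runs once counterclockwise around a convex polygon $P$. Its outer normals are the $v_j$, and the side with normal $v$ has affine length equal to the number of ends of class $v$. So far $y$ is determined only up to a constant, which we now fix.

Let $\eta_0$ be a Thom form of $Z_0$ supported in $\mathrm{Int}\,W$. Then $\eta-\eta_0=d\zeta$ on $W$. Near $\partial W$, the form $\zeta-y\cdot d\theta$ is closed, so it is cohomologous to a constant combination of $d\theta_1$, $d\theta_2$ and $d\varphi$. We absorb the first two terms into $y$. By Lemma \ref{lem:framing}, the class of $d\varphi$ extends over $W$. Hence we may assume that $\zeta=y\cdot d\theta$ near $\partial W$.

Extend $\zeta$ over $N$ by $\chi(r)\,y(\varphi)\cdot d\theta$, where $\chi$ is non-decreasing, vanishes near $r=0$, and equals $1$ near $r=r_0$. Then $\eta=\eta_0+d\zeta$ is a closed form on $Y$ that vanishes near $L$, and
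\begin{equation}\label{eq:class}
[\eta]=k[\omega_1]\in H^2(Y,L).
\end{equation}

\begin{lemma}\label{lem:polygon}
The polygon $P$ is two-dimensional and contains $0$. Its side with outer normal $v$ lies on the line $\langle\,\cdot\,,v\rangle=h(v)$.
\end{lemma}

\begin{proof}
Let $v$ be one of the $v_j$. The boundary of $B_v$ is a negatively oriented orbit of class $v$. Also $\int_{B_v}\eta=Z\cdot B_v$, because the averaging changed $\eta$ by the differential of a multiple of $d\varphi$. Stokes' theorem gives
\[
\langle y(\varphi_v),v\rangle=-\int_{B_v}d\zeta=Z_0\cdot B_v-Z\cdot B_v=h(v).
\]
Suppose that $P$ were a segment with normals $\pm v$. Then $h(v)+h(-v)=0$, which contradicts $h\ge0$ and \eqref{eq:height}. So $P$ is the intersection of the half-planes $\langle\,\cdot\,,v_j\rangle\le h(v_j)$, and each of them contains $0$.
\end{proof}

In particular, $P$ does not depend on the thickness of the tubular neighbourhood.

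\subsection{Inflation}\label{subsec:inflation}
For $\lambda\in[0,1]$, put
\[
\Omega_\lambda=\delta\omega_2+(1-\delta)\Big((1-\lambda)\omega_1+\frac\lambda k\,\eta\Big).
\]
Then $\Omega_0=\omega$. Each $\Omega_\lambda$ vanishes on $L$, and by \eqref{eq:class} its class in $H^2(Y,L)$ is that of $\omega$. By \eqref{eq:semipos}, it is symplectic on $W$.

On $N$ we have $\Omega_\lambda=d(X_\lambda\cdot d\theta)$, where
\[
X_\lambda=a\,x+a'\chi(r)\,y(\varphi),\qquad a=1-\lambda(1-\delta)\in[\delta,1],\qquad a'=\lambda(1-\delta)/k\in[0,1].
\]
The Jacobian of $X_\lambda$ in the coordinates $(r,\varphi)$ is
\[
a^2r+aa'\chi\sum_j\rho_j\langle e,v_j\rangle+aa'r\chi'\langle y,e\rangle+a'^2\chi\chi'\sum_j\rho_j\,h(v_j).
\]
The second and fourth terms are non-negative. Off the supports of the $\rho_j$, the point $y(\varphi)$ maximizes $\langle\,\cdot\,,e(\varphi)\rangle$ on $P$. Since $0\in P$, we have $\langle y,e\rangle\ge0$ there. On the supports, $\langle y,e\rangle$ is bounded below by a quantity that tends to zero as the tubular neighbourhood shrinks. So for a thin enough neighbourhood, $X_\lambda$ is an orientation-preserving local diffeomorphism, and $\Omega_\lambda$ is symplectic on all of $Y$. Moser's argument gives an isotopy that preserves $L$ and identifies $\Omega_1$ with $\omega$.

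Put $\Delta=(1-\delta)P/k$. On the circle $r=r_0$,
\[
X_1=\delta r_0\,e(\varphi)+(1-\delta)\,y(\varphi)/k .
\]
The second term runs around $\partial\Delta$, and the first points out of $\Delta$. So this curve misses $\Delta$ and winds once around it. Hence every point of a neighbourhood $U$ of $\Delta$ has exactly one preimage under $X_1$, and the preimage of $0$ is $0$. The map $(\theta,u)\mapsto(\theta,X_1^{-1}(u))$ is therefore a symplectic embedding of $T\times U$ into $(Y,\Omega_1)\cong(Y,\omega)$. It takes $T\times\{0\}$ to $L$.

For each direction $v$ that occurs as the end of a plane, choose one such plane $\beta_i$, and let $e_i$ be the side of $\Delta$ with outer normal $v=-\partial\beta_i$. By Lemma \ref{lem:polygon} and \eqref{eq:height}, this side lies on the line
\[
\langle x,v\rangle=a_i:=(1-\delta)\,\omega_1(\beta_i).
\]
By \eqref{eq:action}, $(1-\delta)^2\omega(\beta_i)\le a_i\le\omega(\beta_i)$. Each plane contributes $(1-\delta)/k$ to the affine length of its side. By \eqref{eq:planes}, the total length of the $e_i$ is at least $(1-\delta)(c_1\cdot\omega-\epsilon/2)$. For small $\delta$ this proves Theorem \ref{thm:main}. \qed

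\section{Applications}\label{sec:app}

\begin{lemma}\label{lem:positive}
$\Psi(L)>0$.
\end{lemma}

\begin{proof}
We work in $Y\setminus L$, with cylindrical coordinate $s=\log r$. Fix a generic tame $J_0$ that is standard near $L$. Every $J_0$-curve leaves the Weinstein chart, so by monotonicity its area is at least some $\hbar>0$.

Let $\beta$ be a radial Maslov index two disc. Join $J_0$ by a generic path $J_t$, standard near $L$, to a structure for which $\beta$ is holomorphic. Consider all simple $J_t$-curves of genus zero with $c\ge1$ and area at most $\omega(\beta)$. Among those of least area, take one of largest action; it exists by (d).

Non-immersed curves have codimension two in its parametrized moduli space. So fixing generic distinct orbits and $c-1$ generic points cuts out a non-empty $1$-manifold of immersed curves. By (c), this manifold submerses onto the $t$-interval. It is also compact. Any other limit would contain a simple genus zero curve with $c\ge1$ having either smaller area, or the same area and larger action. The manifold therefore reaches $t=0$, and $\omega(\beta)\ge\hbar$.
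\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $l_i$ be the affine length of $e_i$ in Theorem \ref{thm:main}. Since $0\in\Delta$, the polygon contains the triangles with apex $0$ over the sides $e_i$. Thus
\[
\mathrm{vol}(T\times\Delta)=\mathrm{area}(\Delta)\ \ge\ \frac12\sum_i a_il_i\ \ge\ \frac12(1-\epsilon)\,\Psi(L)\,(c_1\cdot\omega-\epsilon).
\]
We may shrink $U$ to be convex. If $L$ is monotone, then $\omega=\Psi(L)\,c$ on $H_2(Y,L)$, so $\Psi(L)\,c_1\cdot\omega=\omega\cdot\omega$. As $\epsilon$ is arbitrary, this proves (1).

For (2), let $\beta$ be a plane of $Z$ with area at most $R$ and end of class $v$. The tori $T\times\{r\,e(\varphi_v)\}$, for $0\le r\le r_0$, are pairwise disjoint and $\Omega_1$-Lagrangian. The last of them bounds the embedded disc $\beta\subset W$, which has Maslov index two. The form $\eta$ vanishes on this disc, so $\Omega_1$ restricts there to $\delta\omega_2$. The disc is therefore symplectic, with area at most $2\delta R$. Since $\delta$ was chosen after $R$, this is as small as we like.
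\end{proof}

Comparing volumes in Corollary \ref{cor:main}(1) gives
\[
\Psi(L)\le\frac{\omega\cdot\omega}{c_1\cdot\omega}
\]
for every Lagrangian torus, and a torus that nearly attains this bound has a fibration filling nearly all of $Y$. For example, let a line in $\PP^2$ have area $1$. Then every Lagrangian torus has $\Psi(L)\le1/3$, and it is a fibre of a fibration filling the fraction $3\Psi(L)-\epsilon$ of the volume.

\begin{remark}\label{rmk:limits}
Integrating $\eta\wedge\eta$ over $W$ and over $N$ gives
\[
k^2\,\omega_1\cdot\omega_1=Z\cdot Z+2\,\mathrm{area}(P).
\]
By \eqref{eq:adj} and \eqref{eq:action}, the components with $c=1$ contribute $O(k)$ to $Z\cdot Z$. So the volume missed by the fibration is, up to small errors, the self-intersection of the components with $c\le0$, divided by $2k^2$. These are higher genus analogues of the discs that form the walls of a scattering diagram. For them $d\le2g-2$, so the Abel--Jacobi map is no longer the projective bundle used in Step 3, and our argument does not force them to break. We do not know whether their contribution can always be made negligible.
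\end{remark}

\end{document}
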